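# Nodal domains of Dirichlet eigenfunctions under symmetric deformation of the ball. Application to Pleijel's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Pleijel's constant can vanish for a Euclidean domain. In every dimension $d\ge4$, there are strictly convex domains with real-analytic boundary, arbitrarily close to a ball, for which every Dirichlet eigenfunction of the $k$th eigenvalue has $O(k^\gamma)$ nodal domains, where $\gamma=(\lceil d/2\rceil+1)/d<1$. Moreover, all but $O(N^\gamma)$ of the first $N$ eigenfunctions have exactly two nodal domains. The main step is a transversality theorem for symmetric perturbations of the boundary.

## 1. Introduction

Consider a bounded domain $\Omega\subset\mathbb R^d$ with smooth boundary, and the Dirichlet problem
$$-\Delta u=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .\tag{1.1}$$
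Its eigenvalues, repeated according to multiplicity, are $\lambda_1<\lambda_2\le\lambda_3\le\cdots$. Let $\mathcal E_k$ be the real eigenspace of $\lambda_k$. The *nodal domains* of $u\in\mathcal E_k$ are the connected components of $\{u\ne0\}$, and $\beta_0(u)$ is their number. We set
$$\mathcal N_k(\Omega)=\max\{\beta_0(u)\mid 0\ne u\in\mathcal E_k\},\qquad \mathrm{Pl}(\Omega)=\limsup_{k\to\infty}\frac{\mathcal N_k(\Omega)}{k}.$$
The number $\mathrm{Pl}(\Omega)$ is *Pleijel's constant*. The classical upper bounds read as follows.

**Theorem 1.1** (Courant [6], Pleijel [15], Bérard–Meyer [1]). *One has $\mathcal N_k(\Omega)\le k$. If $d\ge2$, then $\mathrm{Pl}(\Omega)<1$.*

Much less is known about lower bounds. In particular, one may ask whether Courant's bound always has the right order of magnitude, that is, whether $\mathrm{Pl}(\Omega)>0$ for every domain. Earlier work points in two directions.

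*Many nodal domains.* Pleijel's constant is positive in the separable examples for which it has been computed, such as rectangles and the disk, see [2, 16, 3]. For chaotic billiards, a linear growth of the nodal count is predicted by Blum, Gnutzmann and Smilansky [2] and by Bogomolny and Schmit [4]. Nazarov and Sodin [13] proved the corresponding statement for random spherical harmonics.

*Few nodal domains.* Stern [18] found eigenfunctions of the square with arbitrarily large eigenvalue and two nodal domains. They are special elements of multiple eigenspaces, and they give no upper bound on $\mathcal N_k$. The result closest to ours is due to Jung and Zelditch [9]. For a generic Kaluza–Klein metric on a nontrivial circle bundle over a closed surface, they show that every eigenfunction which is not invariant under the circle has two nodal domains. Cianci, Judge, Lin and Sutton [5] extended this to torus-invariant metrics on closed manifolds. These proofs perturb the metric throughout the manifold. For a Euclidean domain the metric is fixed, and only the boundary can move.

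To our knowledge, no smooth Euclidean domain with $\mathrm{Pl}(\Omega)=0$ was known. Our main result is the following.

**Theorem 1.2.** *Let $d\ge4$ and $\gamma=(\lceil d/2\rceil+1)/d$. There exist strictly convex domains $\Omega\subset\mathbb R^d$ with real-analytic boundary, arbitrarily $C^\infty$-close to the unit ball, with the following properties, for some constant $C=C(\Omega)$.*

1. *For all $k$, one has $\mathcal N_k(\Omega)\le Ck^\gamma$. In particular, $\mathrm{Pl}(\Omega)=0$.*
2. *For all $N$, one has $\#\{k\le N\mid \mathcal N_k(\Omega)\ne2\}\le CN^\gamma$.*

The domains are generic among those invariant under the diagonal torus of $SU(\lfloor d/2\rfloor)$. We use the mechanism of [9]: if a complex function transforms by a nontrivial character and has transverse zeros, then its real part has two nodal domains. This is far from true for the eigenfunctions of the ball, most of which vanish on whole spheres. The difficulty is to make all zeros transverse by moving the boundary alone.

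We follow Uhlenbeck's approach [20], but the surjectivity which it requires is not available a priori. We show instead that it fails only on a set of infinite codimension. For this we test a second variation against rapidly oscillating functions, a method due to Henry [7].

### Organization of the paper

In Section 2, we describe the deformations and prove a rigidity property of the Dirichlet-to-Neumann operator (Lemma 2.4). In Section 3, we deduce that a generic symmetric domain has irreducible eigenspaces (Proposition 3.1), and that its complex eigenfunctions have transverse zeros (Proposition 3.2). In Section 4, we count nodal domains.

**Remark 1.3.** The method does not apply when $d=2$ or $3$. It also does not answer Hoffmann-Ostenhof's question [8], whether the nodal count is always unbounded. For the exceptional eigenfunctions in Assertion (2), we only have the bound in Assertion (1).

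## 2. Deforming the boundary

### 2.1. Geometric framework: the space $X$

Let $n=\lfloor d/2\rfloor\ge2$, and write $\mathbb R^d=\mathbb C^n\times\mathbb R^{d-2n}$, with complex coordinates $z_j=r_je^{i\theta_j}$. The connected torus
$$T=\{(t_1,\dots,t_n)\in U(1)^n\mid t_1\cdots t_n=1\}$$
acts by $z_j\mapsto t_jz_j$. The action is free on
$$\mathcal O=\{x\in\mathbb R^d\mid \text{at most one of the } z_j \text{ vanishes}\}.$$
The complement of $\mathcal O$ is a finite union of linear subspaces of codimension $4$.

The characters of $T$ are $\chi_m(t)=t_1^{m_1}\cdots t_n^{m_n}$, where $m\in\mathbb Z^n$ is defined modulo $(1,\dots,1)$. A function $f$ has *weight* $\chi$ if $f(tx)=\chi(t)f(x)$. It is *invariant* if it has weight $1$.

Let $X$ be the separable Hilbert space of real invariant functions on $\mathbb S^{d-1}$ whose expansion $\rho=\sum_\ell\rho_\ell$ in spherical harmonics satisfies $\sum_\ell e^{2\ell}\|\rho_\ell\|_{L^2}^2<\infty$. Its elements are real-analytic. It embeds continuously and densely in the space of smooth real invariant functions. For $\rho\in X$, define
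$$\Omega_\rho=\{r\omega\mid \omega\in\mathbb S^{d-1},\ 0\le r<e^{\rho(\omega)}\}.$$
This domain is invariant and star-shaped, with connected analytic boundary. It is strictly convex when $\rho$ is small.

In the rest of this section, $\Omega=\Omega_\rho$. We denote the outer unit normal by $\nu$, and we write $f_\nu=\partial_\nu f$. If $(\Delta+\lambda)f=0$ near $\partial\Omega$ and $f=0$ on $\partial\Omega$, then $f_\nu$ is analytic [12].

The reason for choosing $T$, and not the whole of $U(1)^n$, is the following lemma.

**Lemma 2.1.** *Let $\sigma\in C^\infty(\partial\Omega)$ have weight $\chi$. Let $\vartheta$ be a smooth determination of $\arg\sigma$ on a nonempty connected open subset of $\partial\Omega$ on which $\sigma z_1\cdots z_n\ne0$. If the tangential gradient of $\vartheta$ is everywhere tangent to the orbits of $T$, then $\chi=1$ and $\vartheta$ is constant.*

*Proof.* Write $\chi=\chi_m$. The gradient has the form $\sum v_j\partial_{\theta_j}$, with $\sum v_j=0$. Hence $d\vartheta$ is the restriction to $\partial\Omega$ of $\sum v_jr_j^2\,d\theta_j$. By the weight condition, $\sum v_jr_j^2s_j=\sum m_js_j$ whenever $\sum s_j=0$. Therefore $v_jr_j^2=m_j+c$, with $c$ independent of $j$, and $c$ is determined by
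$$\sum_j(m_j+c)\,r_j^{-2}=0.\tag{2.1}$$

Equation (2.1) defines a function $c(r_1,\dots,r_n)$ on an open subset of $\mathbb R^d$. The functions $c$ and $\theta_j$ are constant along rays from the origin. The form $\sum(m_j+c)\,d\theta_j$ is thus the pull-back of $d\vartheta$ under the radial projection onto $\partial\Omega$, so that it is closed on an open cone. This gives $dc\wedge\sum d\theta_j=0$, and hence $dc=0$.

By (2.1), all the $m_j$ are then equal to $-c$. It follows that $\chi=1$ and that all the $v_j$ vanish. ∎

### 2.2. Preliminary formulas

Let $\lambda$ be an eigenvalue of $\Omega$, and let $E$ be its complex eigenspace. It is a direct sum of weight spaces.

Choose a smooth invariant function $\eta$, equal to $0$ near the origin and to $1$ near $\partial\Omega$. For small $h\in X$, the map $x\mapsto e^{\eta(x)h(x/|x|)}x$ is an equivariant diffeomorphism from $\overline\Omega$ onto $\overline{\Omega_{\rho+h}}$. The pulled-back Laplacian depends smoothly on $h$, as an operator between Sobolev spaces of any order.

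Let $E(h)$ be the sum of the eigenspaces of $\Omega_{\rho+h}$ whose eigenvalues are near $\lambda$. By perturbation theory [10, Chap. VII], the pulled-back spectral projection onto $E(h)$ is smooth in $h$. In particular, $E(h)$ is isomorphic to $E$ as a representation of $T$. We call $\lambda$ *stable* if $E(h)$ is a single eigenspace for all small $h$. In that case, the eigenvalue and the reduced resolvent are also smooth in $h$.

For $\phi\in C^\infty(\partial\Omega)$, let $P\phi$ be the unique function $w$ such that
$$w|_{\partial\Omega}=\phi,\qquad(\Delta+\lambda)w\in E,\qquad w\perp E .$$
Define $\Lambda\phi=\partial_\nu P\phi$. The operators $P$ and $\Lambda$ preserve weights and commute with complex conjugation.

**Lemma 2.2.** *The operator $\Lambda$ is a classical pseudodifferential operator of order $1$ on $\partial\Omega$, with principal symbol $|\xi|$.*

*Proof.* Take $W\in C_c^\infty(\Omega)$, with $W\ge0$ and $W\not\equiv0$. The Dirichlet problem for $\Delta+\lambda+iW$ is uniquely solvable. Indeed, an element $w$ of the kernel satisfies $\int W|w|^2=0$, so that it solves $(\Delta+\lambda)w=0$ and vanishes on an open set.

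Let $P'$ be the corresponding Poisson operator. The Dirichlet-to-Neumann operator $\partial_\nu P'$ is classical of order $1$, with principal symbol $|\xi|$, see [11] and [19, Chap. 7]. Let $\Pi$ be the orthogonal projection onto $E$, and let $R$ be the reduced inverse of the Dirichlet realization of $\Delta+\lambda$. Then
$$P=P'+iRWP'-\Pi P'.$$
The last two terms have smooth kernels. ∎

Let $\mathcal V$ be the space of smooth real invariant functions on $\partial\Omega$. Along the deformation $s\mapsto\Omega_{\rho+sh}$, the normal velocity of the boundary at $s=0$ is
$$V_h(y)=h(y/|y|)\;y\cdot\nu(y).$$
Since $y\cdot\nu>0$, the functions $V_h$, for $h\in X$, are dense in $\mathcal V$. A dot denotes the derivative at $s=0$. For functions on $\Omega_{\rho+sh}$, it is taken at a fixed point.

Assume that $\lambda$ is stable. Let $f_s\in E(sh)$ be a smooth family of unit vectors of weight $\chi$, with $f_0=f$. Differentiating (1.1) gives $(\Delta+\lambda)\dot f=-\dot\lambda f$ in $\Omega$, and $\dot f=-V_hf_\nu$ on $\partial\Omega$. We obtain Hadamard's formulas,
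$$\dot\lambda=-\int_{\partial\Omega}V_h|f_\nu|^2,\qquad \dot f+P(V_hf_\nu)\in E.\tag{2.2}$$

Given $f$ and $h$, the family can be chosen such that
$$\dot f=-P(V_hf_\nu).\tag{2.3}$$
To see this, extend $\dot f+P(V_hf_\nu)$ to a smooth family $e_s\in E(sh)$ of weight $\chi$. The family $f_s-se_s$ has derivative $-P(V_hf_\nu)$, which is orthogonal to $f$. Its norm is therefore $1+O(s^2)$, and normalizing it does not change the derivative.

**Lemma 2.3.** *Let $v_s,w_s$ be smooth families of functions which vanish on $\partial\Omega_{\rho+sh}$, together with their Laplacians. Let $F_s$ be the function $\partial_\nu v_s\,\overline{\partial_\nu w_s}$, transported radially to $\partial\Omega$. Then, with $v=v_0$ and $w=w_0$,*
$$\dot F=\partial_\nu\dot v\;\overline{w_\nu}+v_\nu\,\overline{\partial_\nu\dot w}+D_hF_0,$$
*where $D_h$ is a real differential operator on $\partial\Omega$ which does not depend on $v$ and $w$.*

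*Proof.* We have $F_s(y)=(\nabla v_s\cdot\overline{\nabla w_s})(e^{sh}y)$. Let $H$ be the sum of the principal curvatures. Since $v=\Delta v=0$ on $\partial\Omega$, we have $\nabla^2v(\nu,\nu)=-Hv_\nu$, and likewise for $w$. Hence $\partial_\nu(\nabla v\cdot\overline{\nabla w})=-2HF_0$. The formula follows, with $D_h=h\,y^{\top}\!\cdot\nabla-2HV_h$, where $y^\top$ is the tangential part of $y$. ∎

### 2.3. A rigidity property of $\Lambda$

**Lemma 2.4.** *Let $a,b$ be analytic functions on $\partial\Omega$, each having a weight, with $a\not\equiv0$.*

1. *Assume that $|a|=|b|$, and that $\operatorname{Re}\big(\bar a\,\Lambda(Va)-\bar b\,\Lambda(Vb)\big)=0$ for all $V\in\mathcal V$. Then $b=ca$ or $b=c\bar a$, for some constant $c$.*
2. *Assume that $a$ and $b$ have the same weight $\chi\ne1$, that $a\bar b$ is real, and that the map $V\mapsto\operatorname{Im}\big(\bar b\,\Lambda(Va)-\bar a\,\Lambda(Vb)\big)$ has finite rank on $\mathcal V$. Then $b=ca$, for some constant $c$.*

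*Proof.* We may assume that $b\not\equiv0$. The set $U=\{ab\,z_1\cdots z_n\ne0\}$ is then open, dense and invariant in $\partial\Omega$. We call a covector *horizontal* if it annihilates the tangent space to the orbit. At each point of $U$, the horizontal covectors form a space of dimension $d-n\ge2$. Operators on real functions are extended by complex linearity.

**Claim 1.** *Let $B$ be a classical pseudodifferential operator of order $-1$ on $U$, which has finite rank on invariant functions in $C^\infty_c(U)$. Then its principal symbol $\sigma_B$ vanishes on nonzero horizontal covectors.*

Let $\xi\neq0$ be horizontal at $y\in U$. Because the action is free, there exist real invariant functions $\psi$ and $\phi\in C_c^\infty(U)$ such that $d\psi(y)=\xi$, $\phi(y)=1$, and $d\psi\ne0$ on $\operatorname{supp}\phi$. As $\tau\to\infty$,
$$\tau B(\phi e^{i\tau\psi})=\sigma_B(d\psi)\,\phi\,e^{i\tau\psi}+O(\tau^{-1}),$$
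uniformly on $\operatorname{supp}\phi$. The right-hand side tends weakly to $0$ in $L^2(\operatorname{supp}\phi)$. The left-hand side stays in a finite-dimensional space, so that the convergence is strong. Hence $\sigma_B(d\psi)\phi=0$, which proves Claim 1.

For locally defined functions $\varphi,\varphi'$, set $C(\varphi,\varphi')=[[\Lambda,\varphi],\varphi']$. This expression is symmetric and bilinear, and it is a real operator when $\varphi,\varphi'$ are real. It has order $-1$. Its principal symbol is minus the Hessian of $\xi\mapsto|\xi|$, evaluated on $(d\varphi,d\varphi')$. For $|\xi|=1$, this is
$$\langle\xi,d\varphi\rangle\langle\xi,d\varphi'\rangle-\langle d\varphi,d\varphi'\rangle.\tag{2.4}$$

The kernel of $e^{-\varphi}\Lambda e^{\varphi}$ is that of $\Lambda$, multiplied by $e^{\varphi(y')-\varphi(y)}$. Expanding this factor to second order, we find, locally,
$$e^{-\varphi}\Lambda e^{\varphi}\equiv\Lambda+[\Lambda,\varphi]+\tfrac12C(\varphi,\varphi),\tag{2.5}$$
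where $\equiv$ denotes equality modulo operators of order $-2$.

**Claim 2.** *Let $\varphi,\varphi'$ be real. If (2.4) vanishes for all horizontal unit covectors at $y\in U$, then $\nabla\varphi(y)$ or $\nabla\varphi'(y)$ is tangent to the orbit.*

Since $d-n\ge2$, some horizontal unit covector is orthogonal to $d\varphi$. This gives $\langle d\varphi,d\varphi'\rangle=0$. The product of the linear forms $\langle\cdot,d\varphi\rangle$ and $\langle\cdot,d\varphi'\rangle$ then vanishes on the horizontal space, so that one of them does. This proves Claim 2.

*Proof of Assertion (1).* On a small connected open subset of $U$, write $a=e^{\alpha+i\vartheta}$ and $b=e^{\alpha+i\vartheta'}$. By (2.5),
$$\operatorname{Re}\big(a^{-1}\Lambda a-b^{-1}\Lambda b\big)\equiv-\tfrac12C(\vartheta,\vartheta)+\tfrac12C(\vartheta',\vartheta')=-\tfrac12C(\vartheta-\vartheta',\vartheta+\vartheta').$$
The operator on the left is defined on all of $U$. It has order $-1$ by this local formula, and it annihilates invariant functions by assumption.

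By Claims 1 and 2, at each point one of the gradients $\nabla(\vartheta-\vartheta')$ and $\nabla(\vartheta+\vartheta')$ is tangent to the orbit. Both conditions are closed, so that one of them holds on a nonempty open set. Lemma 2.1, applied to $a\bar b$ or to $ab$, shows that $\vartheta-\vartheta'$ or $\vartheta+\vartheta'$ is locally constant there. Thus $b=ca$ or $b=c\bar a$ on an open set, and on all of $\partial\Omega$ by analyticity.

*Proof of Assertion (2).* Since $a\bar b$ is real, the given map equals $a\bar b\,\operatorname{Im}(a^{-1}\Lambda a-b^{-1}\Lambda b)$ on $U$. Locally, $a=e^{\alpha+i\vartheta}$ and $b=\pm e^{\alpha'+i\vartheta}$. The commutators $[\Lambda,\vartheta]$ cancel in (2.5), and we get
$$\operatorname{Im}\big(a^{-1}\Lambda a-b^{-1}\Lambda b\big)\equiv C(\alpha-\alpha',\vartheta).$$

By Claims 1 and 2, at each point $\nabla\vartheta$ or $\nabla(\alpha-\alpha')$ is tangent to the orbit. Since $\chi\ne1$, Lemma 2.1 shows that the first condition holds on no open set. The second one therefore holds everywhere. The function $\alpha-\alpha'=\log|a/b|$ is invariant, so that its gradient is also orthogonal to the orbits, and hence vanishes. Thus $b/a$ is locally constant, and we conclude by analyticity. ∎

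## 3. Domains with the symmetry of a torus

### 3.1. The eigenspaces

An irreducible real representation of $T$ is either trivial of dimension $1$, or of dimension $2$. In the second case, its complexification is spanned by vectors $f$ and $\bar f$, with distinct weights $\chi$ and $\bar\chi$. Let
$$\mathcal G_k=\{\rho\in X\mid \text{the eigenspace }\mathcal E_k\text{ of }\Omega_\rho\text{ is irreducible}\}.$$
Generic irreducibility on symmetric domains was studied by Pereira [14]. The next proposition is a result of this kind. We include the proof, since we need it in the class $X$.

**Proposition 3.1.** *The set $\mathcal G_k$ is open and dense in $X$. For $\rho\in\mathcal G_k$, the eigenvalue $\lambda_k$ is stable.*

*Proof.* Eigenspaces are subrepresentations, and $E(h)$ is isomorphic to $E$. An irreducible eigenspace can therefore not split. This proves openness and stability.

Given a nonempty open subset of $X$, choose in it a point $\rho$ at which $\dim\mathcal E_k$ is minimal. Then $\lambda_k$ is stable at $\rho$, and at all nearby points. Assume that $\mathcal E_k$ is reducible. Then $E$ contains unit vectors $f,g$, each having a weight, such that $g\notin\operatorname{span}(f,\bar f)$.

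Fix $h\in X$, and extend $f,g$ to families $f_s,g_s$ which satisfy (2.3). Apply the first formula in (2.2) to the domain $\Omega_{\rho+sh}$, in an arbitrary direction. It shows that the invariant functions $|\partial_\nu f_s|^2$ and $|\partial_\nu g_s|^2$ have the same integral against a dense set of invariant functions. Hence
$$|\partial_\nu f_s|^2=|\partial_\nu g_s|^2\quad\text{for all small }s.$$

Put $a=f_\nu$ and $b=g_\nu$, so that $|a|=|b|$. Differentiating with Lemma 2.3 and (2.3), we obtain
$$\operatorname{Re}\big(\bar a\,\Lambda(V_ha)-\bar b\,\Lambda(V_hb)\big)=0.$$
By density, this holds for all $V\in\mathcal V$. An eigenfunction is determined by its normal derivative, by unique continuation. Lemma 2.4 (1) therefore gives $g=cf$ or $g=c\bar f$, a contradiction. ∎

### 3.2. The zeros of the complex eigenfunctions

We use the Sard–Smale theorem [17]: the critical values of a smooth Fredholm map between separable Banach manifolds form a meagre set.

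We apply it in the following situation. Let $Y$ be a manifold of dimension $p$, and let $M\subset X\times Y$ be the zero set of a submersion $F$, defined on an open set, with values in $\mathbb R^r$. The projection $M\to X$ is Fredholm of index $p-r$. Its critical points are those at which the differential of $F$ along $Y$ is not onto. In particular, if $r>p$, the whole projection of $M$ is meagre.

**Proposition 3.2.** *For all $\rho\in\mathcal G_k$ outside a meagre set, the following holds. If $f\ne0$ is an eigenfunction of $\lambda_k$ with weight $\chi\ne1$, then $0$ is a regular value of $f:\Omega_\rho\cap\mathcal O\to\mathbb C$.*

*Proof.* By separability, it suffices to work in a small neighborhood $\mathcal W$ of a pair $(\rho_0,x_0)$, where $\rho_0\in\mathcal G_k$, $\dim\mathcal E_k=2$, and $x_0\in\Omega_{\rho_0}\cap\mathcal O$. For $\rho$ near $\rho_0$, we write $\lambda=\lambda_k$. We choose a unit eigenfunction $f=f_\rho$ of weight $\chi$, depending smoothly on $\rho$. Then $E=\operatorname{span}(f,\bar f)$.

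*Step 1. A representation formula.* Let $\kappa\ge0$ be a nonzero radial bump function with small support. With $dt$ the Haar probability measure, set
$$\kappa_x(y)=\int_T\chi(t)\,\kappa(y-tx)\,dt.$$
This function has weight $\chi$. For $(\rho,x)\in\mathcal W$, it is supported in a fixed compact subset of $\Omega_\rho$. Let $G=G_{\rho,x}$ be the solution of weight $\chi$ of
$$(\Delta+\lambda)G=\kappa_x-\langle\kappa_x,f\rangle f,\qquad G|_{\partial\Omega_\rho}=0,\qquad G\perp f.\tag{3.1}$$
It depends smoothly on $(\rho,x)$.

Assume that $f(x)=0$. Let $w$ be smooth on $\overline{\Omega_\rho}$, of weight $\chi$, and such that $(\Delta+\lambda)w\in\mathbb Cf$. The spherical means of $f$ about $x$ vanish. Those of $w$ therefore form a regular radial solution of the Helmholtz equation. It follows that
$$\langle w,\kappa_x\rangle=\int w(y)\,\kappa(y-x)\,dy=c_0\,w(x),$$
where $c_0=c_0(\lambda)$ is positive if the support of $\kappa$ is small enough. In particular, $\langle\kappa_x,f\rangle=0$, and $G_\nu$ is analytic. Green's formula and (3.1) give
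$$c_0\,w(x)=\int_{\partial\Omega_\rho}w\,\overline{G_\nu}.\tag{3.2}$$

*Step 2. If $f(x)=0$, then $G_\nu$ is not a constant multiple of $f_\nu$.* Write $\chi=\chi_m$. If a coordinate $z_j$ of $x$ vanishes, choose the representative $m$ with $m_j=0$. This is possible because $x\in\mathcal O$.

Choose $k_1,\dots,k_n>0$ with $\sum k_j^2=\lambda$, and such that $J_{m_j}(k_jr_j(x))\ne0$ for all $j$. This only excludes finitely many values of each $k_j$, which is possible because $n\ge2$. The function
$$w=\prod_{j}J_{m_j}(k_jr_j)\,e^{im_j\theta_j}$$
solves $(\Delta+\lambda)w=0$ in $\mathbb R^d$, has weight $\chi$, and does not vanish at $x$. By Green's formula, $\int_{\partial\Omega_\rho}w\overline{f_\nu}=0$. By (3.2), $\int_{\partial\Omega_\rho}w\overline{G_\nu}\ne0$. This proves the assertion.

*Step 3. The degenerate zeros.* Call $(\rho,x)\in\mathcal W$ *degenerate* if $f_\rho(x)=0$, and if the real-linear map $h\mapsto\dot f(x)$, from $X$ to $\mathbb C$, is not onto. At a zero, (3.2) applied to $w=\dot f$ gives
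$$c_0\,\dot f(x)=-\int_{\partial\Omega_\rho}V_h\,f_\nu\overline{G_\nu}.$$
The function $f_\nu\overline{G_\nu}$ is invariant. At a degenerate pair, there is therefore some $\zeta\in\mathbb S^1$ such that
$$\Phi(\rho,x,\zeta):=\operatorname{Im}\big(\zeta f_\nu\overline{G_\nu}\big)=0\quad\text{on }\partial\Omega_\rho.$$
By radial projection, we view $\Phi$ as a smooth map from $\mathcal W\times\mathbb S^1$ to $L^2(\mathbb S^{d-1})$. Let $Z$ be the set of triples at which $f_\rho(x)=0$ and $\Phi=0$.

We claim that $\partial_\rho\Phi$ has infinite rank at each point of $Z$. Differentiate (3.1) in a direction $h$ for which $\dot\lambda=0$. Since $\langle\kappa_x,f\rangle=0$, we get $(\Delta+\lambda)\dot G\in\mathbb Cf$, and $\dot G=-V_hG_\nu$ on the boundary. Hence $\dot G+P(V_hG_\nu)\in E$. Together with (2.2), this shows that
$$\dot f=-P(V_hf_\nu),\qquad\dot G=-P(V_hG_\nu),$$
for all $h$ in a subspace of finite codimension.

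Put $a=\zeta f_\nu$ and $b=G_\nu$, so that $a\bar b$ is real. On this subspace, Lemma 2.3 gives
$$\partial_\rho\Phi\cdot h=-\operatorname{Im}\big(\bar b\,\Lambda(V_ha)-\bar a\,\Lambda(V_hb)\big).$$
If $\partial_\rho\Phi$ had finite rank, the right-hand side would have finite rank on $X$, and on $\mathcal V$ by density. Lemma 2.4 (2) would then contradict Step 2. The claim is proved.

Near each point of $Z$, we can thus compose $\Phi$ with $d+2$ linear forms, so as to obtain a submersion which vanishes on $Z$. The variables $(x,\zeta)$ range over a manifold of dimension $d+1$, and $Z$ is covered by countably many such neighborhoods. By the Sard–Smale theorem, the projection of $Z$ to $X$ is meagre. It contains every $\rho$ which belongs to a degenerate pair.

*Step 4. Conclusion.* The map $(\rho,x)\mapsto f_\rho(x)$ is a submersion near each nondegenerate zero. By the Sard–Smale theorem again, for $\rho$ outside a meagre set, the differential $df_\rho(x)$ is onto at all nondegenerate zeros $(\rho,x)$. By Step 3, there are no other zeros when $\rho$ avoids a second meagre set. ∎

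## 4. Proof of Theorem 1.2

By Propositions 3.1 and 3.2, there is a residual set of $\rho\in X$ which belong to every $\mathcal G_k$, and which satisfy the conclusion of Proposition 3.2 for every $k$. By Baire's theorem, it contains arbitrarily small elements. We fix such an element $\rho$, and we set $\Omega=\Omega_\rho$. This domain is strictly convex, has analytic boundary, and is as close to the ball as we wish.

### 4.1. The two-dimensional eigenspaces

The next lemma adapts the topological argument of Jung and Zelditch [9].

**Lemma 4.1.** *Let $f\in C^\infty(\Omega)$ have weight $\chi\ne1$. Assume that $0$ is a regular value of $f$ on $\Omega'=\Omega\cap\mathcal O$. Then the set $\{\operatorname{Re}f>0\}$ is nonempty and connected.*

*Proof.* The set $\Omega'$ is obtained from a convex open set by removing finitely many subspaces of codimension $4$. It is therefore connected and simply connected.

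If $f$ had no zero in $\Omega'$, it would have a continuous argument there. This is impossible, because the argument of $f$ winds nontrivially along the orbits of any circle subgroup on which $\chi$ is nontrivial. Hence $f^{-1}(0)\cap\Omega'$ is a nonempty closed submanifold of $\Omega'$, of codimension $2$. Its complement $Y$ in $\Omega'$ is connected. Moreover, $Y$ contains a small loop along which the argument of $f$ increases by exactly $2\pi$.

Choose a one-parameter subgroup $s\mapsto\tau_s$ of $T$ such that $\chi(\tau_s)=e^{is}$. Moving along it shows that $f$ takes positive real values. It also joins every point of $Y\cap\{\operatorname{Re}f>0\}$, within this set, to a point where $f$ is real and positive.

Let $x,y\in Y$ be two points where $f$ is real and positive. Join them by a path $p:[0,1]\to Y$. After inserting a suitable power of the above loop, we may assume that $f\circ p$ has a continuous argument $\vartheta$ with $\vartheta(0)=\vartheta(1)=0$. Then
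$$s\longmapsto\tau_{-\vartheta(s)}\,p(s)$$
is a path from $x$ to $y$, along which $f$ is real and positive.

Thus $\Omega'\cap\{\operatorname{Re}f>0\}$ is connected. It is dense in $\{\operatorname{Re}f>0\}$, which is therefore connected as well. ∎

If $\dim\mathcal E_k=2$, every nonzero $u\in\mathcal E_k$ is the real part of an eigenfunction $f$ of nontrivial weight. By our choice of $\rho$, Lemma 4.1 applies to $f$ and to $-f$. Hence
$$\dim\mathcal E_k=2\quad\Longrightarrow\quad\beta_0(u)=2\ \text{ for all }0\ne u\in\mathcal E_k.\tag{4.1}$$

### 4.2. The invariant eigenfunctions

Let $N_T(\lambda)$ be the number of linearly independent invariant eigenfunctions of $\Omega$ with eigenvalue at most $\lambda$. Set $q=d-n+1=\lceil d/2\rceil+1$.

**Lemma 4.2.** *There is a constant $C$ such that $N_T(\lambda)\le C\lambda^{q/2}$ for all $\lambda\ge\lambda_1$. Furthermore, a real invariant eigenfunction with eigenvalue $\lambda$ has at most $N_T(\lambda)$ nodal domains.*

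*Proof.* For large $R$, the domain $\Omega$ is contained in the product $D$ of $n$ disks of radius $R$ and, if $d$ is odd, of the interval $(-R,R)$. By the min-max principle in the space of invariant functions, it suffices to prove the first assertion for $D$.

Let $j_{m,l}$ be the $l$th positive zero of $J_m$. The invariant eigenfunctions of $D$ are spanned by the products
$$\prod_{i=1}^nJ_{|m|}\big(j_{|m|,l_i}\,r_i/R\big)\;e^{im(\theta_1+\cdots+\theta_n)},\qquad m\in\mathbb Z,\quad l_1,\dots,l_n\ge1,$$
multiplied, if $d$ is odd, by a sine function of the last variable. These functions are labelled by $1+n+(d-2n)=q$ integers. Since $j_{|m|,l}\ge\max(|m|,l)$, each of these integers is $O(\sqrt\lambda)$ when the eigenvalue is at most $\lambda$. This proves the first assertion.

Let $u$ be a real invariant eigenfunction with eigenvalue $\lambda$. Because $T$ is connected, each nodal domain of $u$ is invariant. The restrictions of $u$ to its nodal domains, extended by zero, span a space of invariant functions in $H^1_0(\Omega)$. This space has dimension $\beta_0(u)$, and the Rayleigh quotient equals $\lambda$ on it. The min-max principle gives $\beta_0(u)\le N_T(\lambda)$. ∎

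### 4.3. End of the proof

By Weyl's law, $\lambda_k\le Ck^{2/d}$. Since $\gamma=q/d$, Lemma 4.2 gives
$$N_T(\lambda_k)\le Ck^{\gamma}.\tag{4.2}$$

Each eigenspace $\mathcal E_k$ is irreducible. If it has dimension $2$, then $\mathcal N_k(\Omega)=2$ by (4.1). Otherwise it is spanned by an invariant function, and $\mathcal N_k(\Omega)\le Ck^\gamma$ by Lemma 4.2 and (4.2). This proves Assertion (1).

The second case occurs for at most $N_T(\lambda_N)$ indices $k\le N$. Assertion (2) therefore follows from (4.2). ∎
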